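\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\CJ}{{\mathcal J}}
\newcommand{\fe}{{\mathfrak e}}
\newcommand{\ac}{{\mathrm{ac}}}
\newcommand{\SL}{{\mathrm{SL}}}
\newcommand{\SU}{{\mathrm{SU}}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\allowdisplaybreaks \numberwithin{equation}{section}

\begin{document}

\title{The Sharp Form of the Schr\"odinger Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how fast the generalized eigenfunctions of a Jacobi matrix can grow at almost every energy in the absolutely continuous spectrum. At almost every such energy, all moments of the transfer matrices are bounded in the mean, uniformly over all intervals of the half-line. Decaying and limit-periodic Schr\"odinger operators show that powers cannot be replaced by any faster function. For ergodic operators it follows that Kotani's conjugacy lies in $L^p$ for every finite $p$, and that this is optimal.
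\end{abstract}

\maketitle

\section{Introduction}

The subordinacy theory of Gilbert and Pearson \cite{GP87}, carried over to Jacobi matrices in \cite{KP92}, shows that the spectrum is absolutely continuous on any set of energies at which all generalized eigenfunctions are bounded; see also \cite{S96}. The Schr\"odinger conjecture asserted the converse: the transfer matrices $T(n,0;E)$ should be bounded in $n$ for almost every $E$ in the essential support $\Sigma_\ac$ of the absolutely continuous spectrum. We refer to \cite{BJLP, MMG93} for its history. It holds for analytic one-frequency potentials \cite{AFK11}, but Avila \cite{A15} disproved it in general by an almost periodic example.

This leaves open how large the eigenfunctions can actually be. Avila's theorem gives unboundedness without a rate. In the other direction, the best published general estimates that we know are those of Last and Simon \cite[Theorems~1.1 and~3.10]{LS99}. For almost every $E\in\Sigma_\ac$, the means $\frac1L\sum_{n\le L}\|T(n,0;E)\|^2$ have a finite lower limit and are $O((\log L)^{1+\delta})$, so that $\|T(n,0;E)\|=O(n^{1/2}(\log n)^{1/2+\delta})$. More is known about these quadratic means under a Szeg\H{o} condition \cite{BN26, MNT91, T00} and for ergodic coefficients \cite{ALS10, DS83}.

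We settle the question with matching upper and lower bounds. The conjecture becomes true when the supremum is replaced by the $L^p$ mean for any finite $p$. This holds simultaneously on all intervals, however far they are from the origin. It becomes false again as soon as $t^p$ is replaced by a function that is not polynomially bounded.

There is a classical model for the positive result. The partial sums of the Fourier series of an integrable function may be unbounded everywhere. By theorems of Marcinkiewicz and Zygmund \cite[Chapter~XIII]{Z59} and of Rodin \cite{Ro89}, they are nevertheless bounded in every $L^p$ mean, and have bounded mean oscillation in $n$, almost everywhere.

Our main tool is the Jitomirskaya--Last length scale \cite{JL99}, in the determinant form of Killip, Kiselev, and Last \cite{KKL03}. This quantity is a superadditive function of the interval. We show that it is almost additive at almost every $E\in\Sigma_\ac$, and a John--Nirenberg argument then gives all moments. The defect of additivity of such determinants also appears in the work of Bessonov and Denisov \cite{BD21} on the Szeg\H{o} condition. The examples combine Wigner--von Neumann resonances with the slow deformation of periodic potentials used in \cite{A15}.

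Section~\ref{s.2} states the results. Section~\ref{s.3} contains estimates for Weyl functions, and Section~\ref{s.4} compares these functions with solutions at real energies. The two main theorems are proved in Sections~\ref{s.5} and~\ref{s.6}, and the corollaries in Section~\ref{s.7}.

\section{Setting and Main Results}\label{s.2}

Let $a_n>0$ and $b_n\in\R$, $n\geq1$, satisfy
\begin{equation}\label{e.bdd}
0<\inf a_n\le\sup a_n<\infty,\qquad \sup|b_n|<\infty,
\end{equation}
and put $a_0=1$. A \emph{solution} is a sequence $(u(n))_{n\ge0}$ with
\[
a_nu(n+1)+b_nu(n)+a_{n-1}u(n-1)=zu(n),\qquad n\ge1.
\]
With the boundary condition $u(0)=0$, the left-hand side defines the Jacobi matrix $J$ on $\ell^2(\{1,2,\dots\})$. If $a_n=1$ and $b_n=V(n)$, we call $J$ the Schr\"odinger operator with potential $V$.

The vectors $X_n=(u(n+1),a_nu(n))^\top$ obey $X_n=T(n,l;z)X_l$, where
\[
T(n,l;z)=A_n(z)\cdots A_{l+1}(z),\qquad
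A_n(z)=\frac1{a_n}\begin{pmatrix}z-b_n&-1\\a_n^2&0\end{pmatrix}
\]
for $n\ge l$, and $T(l,n;z)=T(n,l;z)^{-1}$. These matrices have determinant $1$. With $m_0(z)=\langle\delta_1,(J-z)^{-1}\delta_1\rangle$ and $\C_+$ the upper half-plane, let
\[
\Sigma_\ac=\{E\in\R: m_0(E+i0)\text{ exists and belongs to }\C_+\}.
\]
``Almost every $E$'' refers to Lebesgue measure. An \emph{interval} is a set $I=(l,n]=\{l+1,\dots,n\}$ with $0\le l<n$, and $|I|=n-l$.

\begin{theorem}\label{t.upper}
Assume \eqref{e.bdd}. For almost every $E\in\Sigma_\ac$, the following hold for all $p\in[1,\infty)$ and all $\varepsilon>0$:
\begin{itemize}
\item[{\rm (a)}] $\displaystyle\sup_I\frac1{|I|^2}\sum_{j,k\in I}\|T(j,k;E)\|^p<\infty$, where $I$ ranges over all intervals;
\item[{\rm (b)}] $\displaystyle\sup_{L\ge1}\frac1L\sum_{n=1}^L\|T(n,0;E)\|^p<\infty$;
\item[{\rm (c)}] $\displaystyle\sup_{l\ge0}\,\sup_{n\ge1}\,n^{-\varepsilon}\|T(l+n,l;E)\|<\infty$.
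\end{itemize}
\end{theorem}

\begin{theorem}\label{t.lower}
Let $\Phi:[0,\infty)\to[0,\infty)$ be non-decreasing and not polynomially bounded.
\begin{itemize}
\item[{\rm (a)}] There is a potential with $V(n)\to0$ and $\Sigma_\ac=[-2,2]$ up to a null set such that, for almost every $E\in[-2,2]$, every non-trivial solution satisfies
\[
\Phi(|u(n)|)\ge n^2\quad\text{for infinitely many }n.
\]
\item[{\rm (b)}] There is a limit-periodic potential on $\Z$ whose spectrum $\fe$ has measure at least $3$ and has the following properties. For each element of the hull, the half-line operator has $\Sigma_\ac=\fe$ up to a null set. For almost every $E\in\fe$, each element of the hull, and each $\eta>0$,
\[
\Phi(\eta\|T(n,0;E)\|)\ge n^2\quad\text{for infinitely many }n.
\]
\end{itemize}
\end{theorem}

Together, the theorems identify all valid weakenings of the conjecture of the following two kinds.

\begin{coro}\label{c.iff}
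Let $\Phi:[0,\infty)\to[0,\infty)$ and $g:\{1,2,\dots\}\to(0,\infty)$ be non-decreasing.
\begin{itemize}
\item[{\rm (a)}] The bound $\sup_L\frac1L\sum_{n\le L}\Phi(\|T(n,0;E)\|)<\infty$ holds for every $J$ and almost every $E\in\Sigma_\ac$ if and only if $\Phi$ is polynomially bounded.
\item[{\rm (b)}] The bound $\|T(n,0;E)\|=O(g(n))$ holds for every $J$ and almost every $E\in\Sigma_\ac$ if and only if $\liminf_{n\to\infty}\log g(n)/\log n>0$.
\end{itemize}
\end{coro}

\begin{remark}
The upper left entry of $T(n,0;E)$ is the $n$-th orthonormal polynomial of the spectral measure of $J$, and $\Sigma_\ac$ is null if $\inf a_n=0$ \cite{D78}. Thus, for any compactly supported measure, the orthonormal polynomials are bounded in every $L^p$ mean almost everywhere on the set where the density is positive. Theorem~\ref{t.lower}(a) shows that this is optimal even if $a_n=1$, $b_n\to0$, and the density is positive almost everywhere on $[-2,2]$.
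\end{remark}

We turn to dynamically defined potentials. Let $\vartheta$ be a homeomorphism of a compact metric space $\Omega$, let $\nu$ be an ergodic probability measure of full support, and let $f:\Omega\to\R$ be continuous. Write $T_\omega$ for the transfer matrices of $V_\omega(n)=f(\vartheta^n\omega)$, and $\gamma(E)$ for the Lyapunov exponent. We use two facts from Kotani theory \cite{DS83, S83}; see also \cite{AK06}. First, for $\nu$-almost every $\omega$, the set $\Sigma_\ac$ equals $\{\gamma=0\}$ up to a null set. Second, for almost every $E$ with $\gamma(E)=0$, there is a measurable $B_E:\Omega\to\SL(2,\R)$ with $\|B_E\|\in L^2(\nu)$ and
\begin{equation}\label{e.conj}
B_E(\vartheta\omega)^{-1}\,T_\omega(1,0;E)\,B_E(\omega)\in\mathrm{SO}(2)\quad\text{for $\nu$-almost every }\omega.
\end{equation}

\begin{coro}\label{c.erg}
For almost every $E$ with $\gamma(E)=0$,
\[
\max_{\omega\in\Omega}\|T_\omega(n,0;E)\|=n^{o(1)}\qquad\text{and}\qquad\|B_E\|\in\bigcap_{p<\infty}L^p(\nu).
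\]
On the other hand, for each $\Phi$ as in Theorem~\ref{t.lower} there is a limit-periodic family for which $\{\gamma=0\}$ has positive measure and, at almost every point of this set, every measurable solution of \eqref{e.conj} has $\int\Phi(\|B_E\|)\,d\nu=\infty$.
\end{coro}

\section{Preliminaries}\label{s.3}

In Sections~\ref{s.3}--\ref{s.5}, constants may depend on $J$ and $E$, but never on a site or an interval. We write $\dist$ for the distance in the hyperbolic metric $|dz|/\Im z$. By Harnack's inequality, the logarithm of a positive harmonic function on $\C_+$ is $1$-Lipschitz in this metric.

\subsection{Weyl Functions and Flux}

Let $m_n$ be defined like $m_0$, with the first $n$ rows and columns of $J$ deleted. Then
\begin{equation}\label{e.ric}
m_n(z)=a_n^{-2}\Big(b_n-z-\frac1{m_{n-1}(z)}\Big).
\end{equation}
For $z\in\C_+$, the square-summable solution $\psi$ with $\psi(0)=1$ is analytic in $z$, has no zeros, and has $X_n=a_n\psi(n)(-m_n,1)^\top$.

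Define the \emph{flux} of $X\in\C^2$ by $[X]=\Im(X^{(2)}\overline{X^{(1)}})$. It is invariant under $\SL(2,\R)$, and $[(-m,1)^\top]=\Im m$. Every solution satisfies
\begin{equation}\label{e.flux}
[X_{n-1}]-[X_n]=\Im z\,|u(n)|^2.
\end{equation}
For $I=(l,n]$ and $z\in\C_+$, put
\[
\kappa_k(z)=\frac{\Im z}{a_k^2\Im m_k(z)},\qquad D_I(z)=\sum_{k\in I}\log(1+\kappa_k(z)).
\]
Applying \eqref{e.flux} to $\psi$ gives
\begin{equation}\label{e.D}
D_I(z)=\log\frac{[X_l]}{[X_n]}=2\log\Big|\frac{a_l\psi(l)}{a_n\psi(n)}\Big|+\log\Im m_l(z)-\log\Im m_n(z).
\end{equation}

\begin{lemma}\label{l.elem}
{\rm (a)} $D_I(x+iy)$ is non-decreasing in $y$, and $y^{-2}D_I(x+iy)$ is non-increasing.

{\rm (b)} $\kappa_k(z)\le C(1+|z|)^2$, and hence $0<D_I(z)\le C|I|\log(2+|z|)$.

{\rm (c)} For each $z_0\in\C_+$ there is a harmonic function $h$ on $\C_+$ with $|h(z)-D_I(z)|\le2\dist(z,z_0)$.
\end{lemma}

\begin{proof}
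We have $\Im m_k(x+iy)=\int y\,((t-x)^2+y^2)^{-1}d\mu_k(t)$ for a probability measure $\mu_k$ on $[-\|J\|,\|J\|]$. This gives (b). It also shows that $\kappa_k$ increases and $y^{-2}\kappa_k$ decreases with $y$. Since $\log(1+\lambda\kappa)\le\lambda\log(1+\kappa)$ for $\lambda\ge1$, (a) follows. For (c), freeze the last two terms of \eqref{e.D} at $z_0$ and use Harnack's inequality.
\end{proof}

\subsection{A Uniform Schwarz--Pick Estimate}

Let
\[
m_n^\sharp(z)=\frac{\Im z\,|m_n'(z)|}{\Im m_n(z)},\qquad\rho(w,w')=\Big|\frac{w-w'}{w-\overline{w'}}\Big|,
\]
and let $P_z(t)$ be the Poisson kernel of $\C_+$. The next lemma is a quantitative variant of the value distribution argument of Breimesser and Pearson \cite{BP00}, which also underlies Remling's theorem \cite{R11}.

\begin{lemma}\label{l.pick}
For all $n\ge0$ and $z\in\C_+$,
\[
m_n^\sharp(z)\le2\int\rho\big(m_0(t+i0),m_0(z)\big)P_z(t)\,dt.
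\]
The right-hand side tends to $0$ as $z\to E$ non-tangentially, for almost every $E\in\Sigma_\ac$.
\end{lemma}

\begin{proof}
Fix $z$ and $n$. Define $g_0(\zeta)=m_0(z)$ and $g_k(\zeta)=a_k^{-2}(b_k-\bar\zeta-1/g_{k-1}(\zeta))$. Then $g_n$ maps $\C_+$ anti-holomorphically into $\C_+$ and is continuous up to $\R$. For real spectral parameter, \eqref{e.ric} is an automorphism of $\C_+$. Therefore
\[
\rho(m_n(t+i0),g_n(t))=\rho(m_0(t+i0),m_0(z))\qquad\text{for }t\in\Sigma_\ac.
\]
For almost every other $t$, the right-hand side equals $1$.

Let $\varphi(w)=(w-m_n(z))/(w-\overline{m_n(z)})$. Then $|\varphi(w)-\varphi(w')|\le2\rho(w,w')$. Thus $H=\varphi\circ m_n-\varphi\circ g_n$ is a bounded harmonic function whose boundary values are at most $2\rho(m_0(t+i0),m_0(z))$ in modulus. Its complex derivative at $z$ satisfies $|\partial H(z)|=|m_n'(z)|/(2\Im m_n(z))$, because $\varphi\circ g_n$ is anti-holomorphic. Differentiating the Poisson formula and using $|\partial_zP_z(t)|=P_z(t)/(2\Im z)$ proves the inequality.

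For the second claim, let $f=(m_0-i)/(m_0+i)$, and let $E\in\Sigma_\ac$ be a Lebesgue point of the boundary function of $f$. The integrand is at most $|f(t)-f(z)|P_z(t)/(1-|f(z)|)$, and $f(z)\to f(E)$ with $|f(E)|<1$. Hence the integral tends to $0$.
\end{proof}

\subsection{Regular Energies}

For $r>0$, consider the closed set
\[
F_r=\{t\in\R: m_n^\sharp(t+is)\le\tfrac12\text{ for all }n\ge0\text{ and }0<s\le2r\}.
\]

\begin{definition}
An energy $E\in\Sigma_\ac$ is \emph{regular} if $\sup_nm_n^\sharp(z)\to0$ as $z\to E$ non-tangentially, and if there is $r_1\in(0,1)$ such that $E\in F_{r_1}$ and
\begin{equation}\label{e.marc}
\int_{|t-E|<1}\frac{d(t)^{1/2}}{|t-E|^{3/2}}\,dt<\infty,\qquad\text{where }d(t)=\min_{t'\in F_{r_1}}|t-t'|.
\end{equation}
\end{definition}

Almost every $E\in\Sigma_\ac$ is regular. Indeed, by Lemma~\ref{l.pick}, almost every such $E$ has the first property and lies in some $F_{1/k}$. The Marcinkiewicz integral \eqref{e.marc} is finite almost everywhere on $F_{r_1}$ by Fubini's theorem, since $\int_{F_{r_1}}|t-E|^{-3/2}dE\le4d(t)^{-1/2}$.

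From now until the end of Section~\ref{s.5} we fix a regular energy. By shifting the $b_n$, we may assume that it is $E=0$.

\begin{lemma}\label{l.reg}
{\rm (a)} If $|t|\le s'$, $s>0$, and $d(t)\le s\le s'\le2r_1$, then
\[
D_I(t+is)\le C(s/s')^{1/2}D_I(is').
\]
{\rm (b)} As $y\downarrow0$, locally uniformly in $\zeta\in\C_+$,
\[
\sup_n\dist\big(m_n(y\zeta),m_n(iy)\big)\to0,\qquad\sup_I\Big|\frac{D_I(y\zeta)}{D_I(iy)}-\Im\zeta\Big|\to0.
\]
\end{lemma}

\begin{proof}
(a) For $t'\in F_{r_1}$ and $s\le2r_1$ we have $s\,\partial_s\log\kappa_k(t'+is)\ge\frac12$. Choose $t'$ nearest to $t$, so that $|t-t'|\le s$ and $|t'|\le2s'$. Using Harnack's inequality twice,
\[
\kappa_k(t+is)\le C\kappa_k(t'+is)\le C(s/s')^{1/2}\kappa_k(t'+is')\le C(s/s')^{1/2}\kappa_k(is').
\]
By Lemma~\ref{l.elem}(b), $\kappa_k$ and $\log(1+\kappa_k)$ are comparable here, and we sum over $k$.

(b) The first limit follows by integrating $m_n^\sharp$ along the geodesic from $iy$ to $y\zeta$. It implies that $\kappa_k(y\zeta)/\kappa_k(iy)\to\Im\zeta$ uniformly in $k$. The proof of (a) gives $\kappa_k(iy)\le Cy^{1/2}$, and the second limit follows.
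\end{proof}

\section{Uniform Jitomirskaya--Last Asymptotics}\label{s.4}

We compare two functions of an interval. The first is
\[
\Gamma_I(y)=\frac{D_I(iy)}{2y},
\]
which is additive in $I$ for fixed $y$. For the second, let $v_k$ be the first row of $T(k-1,0;0)$ and put
\[
W(I)=\sum_{k\in I}v_k^\top v_k,\qquad\Lambda(I)=\sqrt{\det W(I)}.
\]
Multiplying all $v_k$ on the right by one matrix in $\SL(2,\R)$ does not change $\Lambda$. We call this a change of frame. By Minkowski's determinant inequality, $\Lambda$ is superadditive. Since $\Lambda(\{k,k+1\})=1/a_k$, it follows that
\begin{equation}\label{e.c1}
\Lambda(I)\ge c_1|I|\qquad\text{for }|I|\ge2,
\end{equation}
with $c_1>0$.

We first show that $\Gamma_I$ hardly increases as $y$ decreases to $1/|I|$.

\begin{lemma}\label{l.gamma}
{\rm (a)} There is $C_0$ such that $\Gamma_I(y)\le C_0|I|$ for all $I$ and all $y\ge1/|I|$.

{\rm (b)} For every $\delta>0$ there is $r_0>0$ such that
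\[
\Gamma_I(1/|I|)\le\Gamma_I(r)+\delta|I|\qquad\text{whenever }1/|I|\le r\le r_0.
\]
\end{lemma}

\begin{proof}
Let $0<y\le r\le r_1$ and $0<\varepsilon\le1$. Put $\Gamma_I^*(y)=\sup_{s\ge y}\Gamma_I(s)$, which is finite by Lemma~\ref{l.elem}(b). Take $h$ from Lemma~\ref{l.elem}(c) with $z_0=iy$. It grows at most logarithmically in the half-plane $\Im z\ge\varepsilon y$, so the Poisson formula holds there. Subtracting the formulas at the heights $y+\varepsilon y$ and $r+\varepsilon y$ gives
\begin{equation}\label{e.poisson}
\frac{h(i(y+\varepsilon y))}y-\frac{h(i(r+\varepsilon y))}r=\int h(t+i\varepsilon y)K(t)\,dt,
\end{equation}
where
\[
0\le K(t)=\frac{r^2-y^2}{\pi(t^2+y^2)(t^2+r^2)}\le\frac1{t^2+y^2}\cdot\frac{r^2}{t^2+r^2}.
\]
We have $\dist(t+i\varepsilon y,iy)\le C\log(2/\varepsilon)+C\log(1+|t|/y)$ and $r^{-1}\log(2r/y)\le C/y$. Hence replacing $h$ by $D_I$ throughout \eqref{e.poisson} causes an error of at most $Cy^{-1}\log(2/\varepsilon)$. After this replacement, the left-hand side is at least $2\Gamma_I(y)-2(1+\varepsilon)^2\Gamma_I(r)$, by Lemma~\ref{l.elem}(a).

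By Lemma~\ref{l.elem}(b), the region $|t|>r_1$ contributes at most $C|I|r^2$ to the integral. For $|t|\le r_1$, apply Lemma~\ref{l.reg}(a) with $s=\varepsilon y+d(t)$ and $s'=y+|t|$, noting that $d(t)\le|t|$:
\[
D_I(t+i\varepsilon y)\le D_I(t+is)\le C(ss')^{1/2}\,\Gamma_I^*(y).
\]
This region therefore contributes at most
\[
C\Gamma_I^*(y)\int_{|t|\le r_1}\frac{(\varepsilon y)^{1/2}+d(t)^{1/2}}{(y+|t|)^{3/2}}\,\frac{r^2}{t^2+r^2}\,dt\le C\big(\varepsilon^{1/2}+\beta(r)\big)\Gamma_I^*(y),
\]
where
\[
\beta(r)=\int_{|t|\le r_1}\frac{d(t)^{1/2}}{|t|^{3/2}}\,\frac{r^2}{t^2+r^2}\,dt.
\]
By \eqref{e.marc} and dominated convergence, $\beta(r)\to0$ as $r\downarrow0$. Altogether,
\begin{equation}\label{e.star}
\Gamma_I(y)\le(1+\varepsilon)^2\Gamma_I(r)+C\big(\varepsilon^{1/2}+\beta(r)\big)\Gamma_I^*(y)+C|I|r^2+\frac Cy\log\frac2\varepsilon.
\end{equation}

(a) Fix $\varepsilon$ and $r$ so that the coefficient of $\Gamma_I^*(y)$ is at most $\frac12$. For $y\ge r$ we have $\Gamma_I(y)\le C'|I|$ by Lemma~\ref{l.elem}(b). For $1/|I|\le y\le r$, \eqref{e.star} gives $\Gamma_I(y)\le C'|I|+\frac12\Gamma_I^*(1/|I|)$. Thus $\Gamma_I^*(1/|I|)\le2C'|I|$.

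(b) Insert (a) into \eqref{e.star}. Choosing $\varepsilon$ small, then $A\ge1$ large and $r_0$ small, we obtain
\[
\Gamma_I(A/|I|)\le\Gamma_I(r)+\tfrac\delta2|I|\qquad\text{for }A/|I|\le r\le r_0.
\]
By (a) and Lemma~\ref{l.reg}(b), after decreasing $r_0$ we also have
\[
|\Gamma_I(y)-\Gamma_I(1/|I|)|\le\tfrac\delta2|I|\qquad\text{for }1/|I|\le y\le A/|I|,\quad1/|I|\le r_0.
\]
These two estimates prove the claim.
\end{proof}

Part (a) of the next lemma is the variation of constants argument of \cite{JL99, KKL03}. Part (b) uses a rescaling limit of the kind employed in \cite{ELS21}. Here the left endpoint of the interval is arbitrary.

\begin{lemma}\label{l.JL}
Let $I=(l,n]$ with $|I|\ge2$. Put $y=1/\Lambda(I)$, $w=m_l(iy)$, and
\[
B=(\Im w)^{-1/2}\begin{pmatrix}\Im w&-\Re w\\0&1\end{pmatrix}.
\]
Use the frame in which $v_k$ is the first row of $T(k-1,l;0)B$. Then
\begin{itemize}
\item[{\rm (a)}] $\tr W(I)\le4\Lambda(I)$;
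\item[{\rm (b)}] $D_I(iy)\to2$ as $|I|\to\infty$, uniformly in $l$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\CJ=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$, $e_1=(1,0)^\top$, and $e=(-i,1)^\top$. Then $[e]=1$, and $Be$ is a multiple of $(-w,1)^\top$. Define
\[
M_k(\zeta)=B^{-1}T(k,l;0)^{-1}T(k,l;y\zeta)B.
\]
We have $A_k(0)^{-1}A_k(z)=1+z\CJ e_1e_1^\top$, and $G^{-1}\CJ=\CJ G^\top$ for $G\in\SL(2,\R)$. Hence
\begin{equation}\label{e.M}
M_k(\zeta)=(1+y\zeta\,\CJ v_k^\top v_k)M_{k-1}(\zeta),\qquad M_l(\zeta)=1.
\end{equation}

(a) Let $u$ be the solution at $z=iy$ with $X_l=Be$. It is a multiple of $\psi$, so its flux is positive, and \eqref{e.flux} gives $y\sum_{k\in I}|u(k)|^2\le1$. Since $u(k)=v_kM_{k-1}(i)e$, \eqref{e.M} yields
\[
u(k)=v_ke+iy\sum_{l<j<k}(v_k\CJ v_j^\top)u(j),\qquad k\in I.
\]
By the Cauchy--Binet formula, $\sum_{l<j<k\le n}(v_k\CJ v_j^\top)^2=\Lambda(I)^2$. The last term thus defines an operator of norm at most $1$ on $\ell^2(I)$, and
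\[
\tr W(I)=\sum_{k\in I}|v_ke|^2\le4\sum_{k\in I}|u(k)|^2\le4/y.
\]

(b) Take any sequence of intervals with $|I|\to\infty$. Then $y\to0$ by \eqref{e.c1}. By (a) and \eqref{e.M}, $\|M_n(\zeta)\|\le e^{4|\zeta|}$ and $M_n'(0)=y\CJ W(I)$. Passing to a subsequence, we may assume that $M_n\to M$ locally uniformly, that $yW(I)\to W_\infty$, and that $D_I(iy)\to2s\in[0,\infty]$. Here $M(0)=1$, $M'(0)=\CJ W_\infty$, and $\det W_\infty=1$. We must show that $s=1$.

For $\zeta\in\C_+$, let $\xi(\zeta)=(\Im w)^{-1/2}B^{-1}(-m_l(y\zeta),1)^\top$. By Lemma~\ref{l.reg}(b), $\xi(\zeta)\to e$. By \eqref{e.D} and the invariance of the flux,
\[
[M_n(\zeta)\xi(\zeta)]=\exp(-D_I(y\zeta))\,[\xi(\zeta)].
\]
Using Lemma~\ref{l.reg}(b) again, we obtain $[M(\zeta)e]=\exp(-2s\Im\zeta)$ on $\C_+$. Since $M(0)=1$, $s$ is finite.

The vector $M_n(\zeta)\xi(\zeta)$ is a multiple of $(-\mu(\zeta),1)^\top$, where $\mu(\zeta)$ is the image of $m_n(y\zeta)$ under an automorphism of $\C_+$ that does not depend on $\zeta$. Therefore $\dist(\mu(\zeta),\mu(i))\to0$. As $M(\zeta)e$ has positive flux, $\mu(\zeta)$ converges to a point of $\C_+$, and this point is independent of $\zeta$. Letting $\zeta\to0$ shows that $M(\zeta)e=f(\zeta)e$ for an entire function $f$ with $f(0)=1$. From $|f(\zeta)|^2=\exp(-2s\Im\zeta)$ we get $f(\zeta)=\exp(is\zeta)$. Thus $is$ is an eigenvalue of $\CJ W_\infty$. This matrix has trace $0$ and determinant $1$, so $s=1$.
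\end{proof}

\begin{lemma}\label{l.add}
{\rm (a)} There is $c_2$ such that $\Lambda(I)\le c_2|I|$ for all $I$.

{\rm (b)} For every $\delta>0$ there is $L\ge2$ such that, whenever an interval $I$ is partitioned into intervals $I_1,\dots,I_q$ of length $L$,
\[
\Lambda(I)\le(1+\delta)\sum_{j=1}^q\Lambda(I_j).
\]
\end{lemma}

\begin{proof}
(a) Suppose that $\Lambda(I)/|I|\to\infty$ along a sequence. Then $|I|\to\infty$ by \eqref{e.bdd}. For any fixed $A$, Lemmas~\ref{l.gamma}(a), \ref{l.elem}(a), \ref{l.reg}(b), and \ref{l.JL}(b) give, far enough along the sequence,
\[
2C_0\ge D_I(i/|I|)\ge D_I(iA/\Lambda(I))=2A+o(1).
\]
This is impossible for $A>C_0$.

(b) Lemma~\ref{l.JL}(b) says that $\Gamma_I(1/\Lambda(I))=(1+o(1))\Lambda(I)$. Since $\Lambda(I)$ is comparable to $|I|$, Lemma~\ref{l.reg}(b) turns this into
\[
\Lambda(I)=\Gamma_I(1/|I|)+o(|I|)\qquad\text{as }|I|\to\infty,
\]
uniformly in the position of $I$. Given $\delta'>0$, we combine this with Lemma~\ref{l.gamma}(b). For large $L$,
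\[
\Lambda(I)\le\Gamma_I(1/L)+2\delta'|I|=\sum_j\Gamma_{I_j}(1/L)+2\delta'|I|\le\sum_j\Lambda(I_j)+3\delta'|I|.
\]
By \eqref{e.c1}, it suffices to take $\delta'=c_1\delta/3$.
\end{proof}

\section{Proof of Theorem~\ref{t.upper}}\label{s.5}

\begin{proof}[Proof of Theorem~\ref{t.upper}]
We prove all three statements at the regular energy $E=0$.

(a) Fix $p$. Put $K=8c_2/c_1$ and $\delta=\frac12K^{-p}$, and take $L$ from Lemma~\ref{l.add}(b). Let $I_0$ be an interval of length $2^NL$. Bisect it repeatedly down to intervals of length $L$, which we call \emph{blocks}. All intervals that arise in this process are called \emph{dyadic}. Write $\widehat W(I)=W(I)/\Lambda(I)$, and choose the frame in which $\widehat W(I_0)=1$. For dyadic $I'\subseteq I$, let
\[
t(I',I)=\tfrac12\tr\big(\widehat W(I)^{-1}\widehat W(I')\big).
\]
Both matrices are positive with determinant $1$. Hence $t(I',I)\ge1$ and $\widehat W(I')\le2t(I',I)\widehat W(I)$.

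Let $\mathcal P$ be a partition of $I$ into dyadic intervals. Since $W$ is additive, $\sum_{I'\in\mathcal P}t(I',I)\Lambda(I')=\Lambda(I)$. Superadditivity and Lemma~\ref{l.add}(b) give $\sum_{I'\in\mathcal P}\Lambda(I')\ge(1-\delta)\Lambda(I)$. Therefore
\begin{equation}\label{e.carl}
\sum_{I'\in\mathcal P}\big(t(I',I)-1\big)\Lambda(I')\le\delta\Lambda(I).
\end{equation}

Call the maximal dyadic intervals $I'\subseteq I$ with $t(I',I)>2$ the \emph{successors} of $I$. They can be completed to a partition by adding blocks. By \eqref{e.carl}, the sum of their $\Lambda$-values is at most $\delta\Lambda(I)$. If $I'$ is a successor and $I''$ is its dyadic parent, then $t(I'',I)\le2$, and so
\[
\widehat W(I')\le\frac{\Lambda(I'')}{\Lambda(I')}\,\widehat W(I'')\le K\,\widehat W(I).
\]

Let $\mathcal G_0=\{I_0\}$, and let $\mathcal G_{g+1}$ consist of the successors of the members of $\mathcal G_g$. Then $\sum_{I\in\mathcal G_g}\Lambda(I)\le\delta^g\Lambda(I_0)$, and $\|\widehat W(I)\|\le K^g$ for $I\in\mathcal G_g$. For a block $I'$, let $I$ be the smallest member of $\bigcup_g\mathcal G_g$ containing it. Then $t(I',I)\le2$, so that $\widehat W(I')\le4\widehat W(I)$. Using superadditivity once more,
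\[
\sum_{\text{blocks }I'}\Lambda(I')\|\widehat W(I')\|^p\le4^p\sum_{g\ge0}(\delta K^p)^g\Lambda(I_0)\le2\cdot4^pc_2|I_0|.
\]
For $k$ in a block $I'$ we have $|v_k|^2\le c_2L\|\widehat W(I')\|$. Consequently,
\[
\sum_{k\in I_0}|v_k|^{2p}\le C_p|I_0|.
\]

Given any interval $I$, choose $I_0\supseteq I\cup\{\max I+1\}$ with $|I_0|\le4L|I|$. For $k\in I$, the matrix $G_k$ with rows $v_{k+1}$ and $a_kv_k$ lies in $\SL(2,\R)$, and $T(j,k;0)=G_jG_k^{-1}$. Hence
\[
\sum_{j,k\in I}\|T(j,k;0)\|^{2p}\le\Big(\sum_{k\in I}\|G_k\|^{2p}\Big)^2\le C_p'|I|^2.
\]

(b) Let $I=(0,L]$, where $L\ge2$ is now arbitrary. Since $m_0(i0)\in\C_+$, the matrix $B$ in Lemma~\ref{l.JL} is bounded independently of $L$. Lemmas~\ref{l.JL}(a) and~\ref{l.add}(a) then give $\sum_{k\in I}\|T(k,0;0)\|^2\le CL$. By this bound, part (a), and Chebyshev's inequality, there is $k\in I$ with
\[
\|T(k,0;0)\|\le C\qquad\text{and}\qquad\sum_{n\in I}\|T(n,k;0)\|^p\le C_pL.
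\]
Now use $T(n,0;0)=T(n,k;0)T(k,0;0)$.

(c) Keep a single term in (a), with $I=(l,l+n]$. Together with \eqref{e.bdd}, this gives $\|T(l+n,l;0)\|\le C_pn^{2/p}$ for every $p$.
\end{proof}

\section{Proof of Theorem~\ref{t.lower}}\label{s.6}

We construct a finite potential that amplifies all solutions by a power of its length and then restores their size, for most energies. In this section, constants in $O(\cdot)$ are absolute, and those in $O_\tau(\cdot)$ depend only on $\tau$. Products are ordered with larger indices to the left.

\subsection{A Resonant Bump}

We begin with a form of the Harris--Lutz transformation \cite{HL75}.

\begin{lemma}\label{l.HL}
Let $G_n=H_n+\sum_\nu e^{i\nu n}C_\nu(n)$ be $2\times2$ matrices, $n_0<n\le n_1$. Suppose that there are at most six frequencies $\nu$, each with $|1-e^{i\nu}|\ge1/D$. Put $C_\nu(n_0)=C_\nu(n_0+1)$. Assume that $\sum_n\|H_n\|\le\varepsilon$ and that, for each $\nu$,
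\[
\max_n\|C_\nu(n)\|+\sum_n\|C_\nu(n)-C_\nu(n-1)\|+\sum_n\|G_n\|\,\|C_\nu(n-1)\|\le\frac\varepsilon D.
\]
If $\varepsilon$ is small enough, then $\prod_n(1+G_n)=1+O(\varepsilon)$.
\end{lemma}

\begin{proof}
Let $Q_n=\sum_\nu e^{i\nu n}C_\nu(n)/(1-e^{-i\nu})=O(\varepsilon)$. Then $G_n=Q_n-Q_{n-1}+H_n'$ with $\sum\|H_n'\|=O(\varepsilon)$. Hence
\[
(1+G_n)(1+Q_{n-1})=1+Q_n+H_n'+G_nQ_{n-1}=(1+Q_n)(1+H_n''),
\]
where $\sum\|H_n''\|=O(\varepsilon)$. The product telescopes.
\end{proof}

For $k\in\R$ and $c>0$, define
\[
R(k)=\begin{pmatrix}e^{ik}&0\\0&e^{-ik}\end{pmatrix},\qquad S(v)=\left(1+icv\begin{pmatrix}1&1\\-1&-1\end{pmatrix}\right)R(k).
\]
For real $v$ we have $S(v)\in\SU(1,1)$. Fix a small $\tau>0$ and an integer $N\ge\tau^{-2}$, and put $P=2N^2+1$. The \emph{bump} with frequency $q$ and amplitude $s$ is the sequence $(v_n)_{|n|\le N^2}$ of length $P$ given by
\[
v_n=s\tau^4\,\frac{\sin2qn}n\quad\text{for }N<|n|\le N^2,\qquad v_n=0\quad\text{for }|n|\le N.
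\]
Let $\mathcal K=\{q\in(0,\pi):|\sin2q|\ge\tau\}$, and let $\sigma=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$.

\begin{lemma}\label{l.bump}
Let $k,q\in\mathcal K$, $\tau\le c\le1/\tau$, and $s\in\C$ with $|s|\le2$. Then
\begin{equation}\label{e.full}
\prod_{|n|\le N^2}S(v_n)=R(kP)+O(\tau^3).
\end{equation}
If $|k-q|\le\frac12N^{-2}$, then with $\beta=s\tau^4c/2$ and $h=\sum_{N<n\le N^2}1/n$,
\begin{equation}\label{e.half}
\prod_{-N^2\le n\le0}S(v_n)=\exp(-\beta h\sigma)\,(1+O(\tau^3))\,R(k(N^2+1)).
\end{equation}
\end{lemma}

\begin{proof}
The bump is unchanged when $(q,s)$ is replaced by $(\pi-q,-s)$. We may thus assume that $k$ and $q$ lie on the same side of $\pi/2$, which is automatic in the case of \eqref{e.half}. Let $\theta=2(k-q)\in(-\pi,\pi)$, and note that $|\beta|\le\tau^3$.

We have $S(v_n)=R(kn)(1+F_n)R(-k(n-1))$, where $F_n=0$ for $|n|\le N$ and otherwise
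\[
F_n=icv_n\begin{pmatrix}1&e^{-2ikn}\\-e^{2ikn}&-1\end{pmatrix}=\frac\beta n\begin{pmatrix}0&e^{-i\theta n}\\e^{i\theta n}&0\end{pmatrix}+\frac\beta n\sum_\nu e^{i\nu n}K_\nu.
\]
Here $\|K_\nu\|\le1$, and $\nu$ runs through $\pm2q$ and $\pm2(k+q)$. These four frequencies have distance at least $\tau$ from $2\pi\Z$. Let $L$ be the point of $[N,N^2]$ nearest to $\lfloor1/|\theta|\rfloor$, with $L=N^2$ if $\theta=0$.

\emph{The outer ranges $L<\pm n\le N^2$.} If these are non-empty, then $L|\theta|\ge\frac12$. Apply Lemma~\ref{l.HL} to $F_n$, with all six frequencies, $H_n=0$, and $D=O(L)$. The coefficients are $O(|\beta|/|n|)$ and their differences are $O(|\beta|/n^2)$. Hence the product of the $1+F_n$ over each outer range is $1+O(|\beta|)$.

\emph{The inner ranges $N<\pm n\le L$.} If these are non-empty, then $L|\theta|\le1$. Put
\[
Y_n=\exp\Big(\beta\sigma\sum_{j\le n,\;N<|j|\le L}\frac1j\Big).
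\]
Since $1/j$ is odd, $Y_{-L-1}=Y_L=1$. For $n$ in an inner range and small $\tau$,
\[
\|Y_{n-1}\|\,\|Y_{n-1}^{-1}\|\le2(L/|n|)^{1/4}\le2N^{1/4}.
\]
Moreover, $Y_n^{-1}(1+F_n)Y_{n-1}=1+G_n$, where
\[
G_n=Y_{n-1}^{-1}\big(F_n-\beta\sigma/n+O(|\beta|^2/n^2)\big)Y_{n-1}=H_n+\sum_\nu e^{i\nu n}C_\nu(n)
\]
with $C_\nu(n)=\frac\beta nY_{n-1}^{-1}K_\nu Y_{n-1}$ and
\[
\|H_n\|=O\big(|\beta|\,|\theta|(L/|n|)^{1/4}+|\beta|N^{1/4}n^{-2}\big).
\]
Thus $\sum\|H_n\|=O(|\beta|)$. Both $G_n$ and $C_\nu(n)$ are $O(|\beta|N^{1/4}/|n|)$, and the differences of $C_\nu(n)$ are $O(|\beta|N^{1/4}/n^2)$. As $N^{-1/2}\le\tau$, Lemma~\ref{l.HL} applies with $D=O(1/\tau)$ and $\varepsilon=O(|\beta|)$. The product of the $1+G_n$ over each inner range is therefore $1+O(|\beta|)$.

Since $Y_n$ is constant between the two inner ranges and equals $1$ at their outer ends, \eqref{e.full} follows. If $|k-q|\le\frac12N^{-2}$, then $L=N^2$ and $Y_0=\exp(-\beta h\sigma)$, which gives \eqref{e.half}.
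\end{proof}

\subsection{Slow Deformation}

The error in \eqref{e.full} is too large to be incurred once for each of the roughly $N^2$ frequencies that we need. We reduce it by switching each bump on and off slowly, as in \cite{A15, FK09}. The set of excluded $k$ will be the same for all frequencies.

\begin{lemma}\label{l.word}
Let $\tau$ be small and $N\ge N(\tau)$. There are real numbers $v_1,\dots,v_Q$, with $Q\le N^8$ and $|v_n|\le1/N$, that have the following property. If
\begin{equation}\label{e.good}
\tau\le c\le1/\tau,\qquad|\sin2k|\ge\tau,\qquad|\sin kP|\ge\tau,
\end{equation}
then the products $S_n=S(v_n)\cdots S(v_1)$ satisfy
\begin{itemize}
\item[{\rm (a)}] $\|S_Q\|\le1+N^{-1/2}$;
\item[{\rm (b)}] $\max_{n\le Q}|S_nZ|\ge N^{\tau^6}|Z|$ for every $Z=(\zeta,\bar\zeta)^\top$, $\zeta\in\C$.
\end{itemize}
\end{lemma}

\begin{proof}
Replacing $k$ by $k+\pi$ only changes the sign of $S(v)$, so we may assume that $k\in\mathcal K$. Choose at most $4N^2$ frequencies $q\in\mathcal K$ such that each point of $\mathcal K$ is within $\frac12N^{-2}$ of one of them. Let $M=2N^3$ and $t_j=j/M$. The \emph{train} with frequency $q$ consists of $M$ consecutive bumps with frequency $q$ and amplitudes $\sin\pi t_j$, $j=0,\dots,M-1$. Our sequence is the concatenation of all trains, so $Q\le24N^7$.

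(a) Fix $q$, and let $f_s$ be the M\"obius map given by the matrix \eqref{e.full}. It is analytic in $s$, it is an automorphism of the unit disk for real $s$, and
\[
f_s(x)=e^{2ikP}x+O(\tau^3)\qquad\text{for }|x|\le1,\ |s|\le2.
\]
We have $|e^{2ikP}-1|\ge2\tau$. By Rouch\'e's theorem, $f_s$ has a unique fixed point in $|x|<\frac12$. This point is analytic in $s$, is $O(\tau^2)$, and vanishes for $s=0$. Its multiplier is $e^{2ikP}+O(\tau^3)$.

Let $x(t)$ and $\lambda(t)$ be the fixed point and the multiplier for $s=\sin\pi t$, and put $\chi=x'/(\lambda-1)$. By Cauchy's estimates, $x''$, $\chi$, and $\chi'$ are $O_\tau(1)$. Since $\lambda\chi=x'+\chi$, the points $\hat x_j=x(t_j)+\chi(t_j)/M$ satisfy
\[
f_{\sin\pi t_j}(\hat x_j)=\hat x_{j+1}+O_\tau(M^{-2}).
\]
These maps are hyperbolic isometries, so the errors add up without being amplified. Hence the product $\Psi_j$ over the first $j$ bumps of the train maps $0$ to $x(t_j)+O_\tau(1/M)$.

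For $\Psi\in\SU(1,1)$ we have $\|\Psi\|^2=(1+|\Psi\cdot0|)/(1-|\Psi\cdot0|)$. Thus $\|\Psi_j\|\le2$ for all $j$. Since $x(1)=0$, we also get $\|\Psi_M\|=1+O_\tau(N^{-3})$. The product over any number of complete trains therefore has norm $1+O_\tau(1/N)$, which proves (a). It follows as well that the image of $Z$ at the start of any bump has norm at least $|Z|/4$.

(b) Consider a train with $|k-q|\le\frac12N^{-2}$, and its bumps with $j=M/2$ and $j=M/2+1$. Both have amplitude at least $\frac12$, so $\beta\ge\tau^5/4$. Apply $R(k(N^2+1))$ to the vectors entering these two bumps, and write the results as $(\zeta_1,\bar\zeta_1)^\top$ and $(\zeta_2,\bar\zeta_2)^\top$. By \eqref{e.full},
\[
\zeta_2=e^{ikP}\zeta_1+O(\tau^3|\zeta_1|).
\]
Since $|\Im\zeta_1|+|\Im(e^{ikP}\zeta_1)|\ge|\zeta_1|\,|\sin kP|$, we have $|\Im\zeta_i|\ge\tau|\zeta_i|/3$ for $i=1$ or $i=2$.

The matrix $\exp(-\beta h\sigma)$ is symmetric and multiplies $(1,-1)^\top$ by $e^{\beta h}\ge\frac12N^\beta$. By \eqref{e.half}, the vector at the center of the corresponding bump has norm at least
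\[
\tfrac12N^\beta\big(|\Im\zeta_i|-O(\tau^3)|\zeta_i|\big)\ge\tfrac{\tau}{100}N^{\tau^5/4}|Z|.
\]
For large $N$, this exceeds $N^{\tau^6}|Z|$.
\end{proof}

\subsection{The Two Examples}

Let $V_0$ be a $p$-periodic potential, and suppose that $|\tr T(p,0;E)|<2$. Then $T(p,0;E)$ has an eigenvector $(w,1)^\top$ with $w\in\C_+$. Denote its eigenvalue by $e^{ik}$, and put
\[
U=\begin{pmatrix}w&\bar w\\1&1\end{pmatrix},\qquad c=\frac1{2\Im w}.
\]
Adding $v$ to $V_0(p)$ multiplies $T(p,0;E)$ on the left by $\left(\begin{smallmatrix}1&-v\\0&1\end{smallmatrix}\right)$. The new transfer matrix over one period is therefore $US(v)U^{-1}$.

Call $E$ \emph{good} for $(V_0,\tau,N)$ if $|\tr T(p,0;E)|<2$ and \eqref{e.good} holds. The functions $k(E)$ and $c(E)$ are real analytic inside the bands, and $k$ is nowhere locally constant. As $P\to\infty$, the proportion of the spectrum on which $|\sin kP|<\tau$ tends to $\frac2\pi\arcsin\tau$. Hence the energies in the spectrum of $V_0$ that are not good have arbitrarily small measure if first $\tau$ is small and then $N$ is large. On the good set, $\|U\|\,\|U^{-1}\|$ has a bound that depends only on $V_0$ and $\tau$.

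Since $\Phi$ is not polynomially bounded, for each $\tau$ there are arbitrarily large $N$ with
\begin{equation}\label{e.Phi}
\Phi(N^{\tau^6/3})\ge N^{18}.
\end{equation}
Indeed, take $N=\lceil t^{3/\tau^6}\rceil$ for a large $t$ with $\Phi(t)\ge t^{60/\tau^6}$. Below, we always choose the $j$-th parameters so that \eqref{e.Phi} holds, $N_j\ge2^j$, and $N_j^{\tau_j^6/6}\ge j$.

\begin{proof}[Proof of Theorem~\ref{t.lower}]
(a) Put $n_1=0$, and suppose that $V$ has been defined on $(0,n_j]$. Choose $\tau_j$ and $N_j>n_j$ so that the good set for $(0,\tau_j,N_j)$ omits measure at most $2^{-j}$ from $[-2,2]$. Append the sequence from Lemma~\ref{l.word}. Then append zeros up to a site $n_{j+1}$ so large that
\[
\frac1{n_{j+1}}\sum_{n\le n_j+Q}\|T(n,0;E)\|^2\le1\qquad\text{for }|E|\le2.
\]
The resulting potential tends to $0$, so the essential spectrum is $[-2,2]$.

By the Borel--Cantelli lemma, almost every $E\in[-2,2]$ is good for all large $j$. For such $E$, Lemma~\ref{l.word}(a) shows that $\|T(n,0;E)\|$ is bounded on the union of the appended stretches of zeros. Hence
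\[
\liminf_{L\to\infty}\frac1L\sum_{n\le L}\|T(n,0;E)\|^2<\infty.
\]
By \cite[Theorem~1.1]{LS99}, the set of energies with this property equals $\Sigma_\ac$ up to a null set. So $\Sigma_\ac=[-2,2]$ up to a null set.

Let $u$ be a non-trivial solution at such an energy. Taking its real or imaginary part, we may assume that it is real, so that $U^{-1}X_n$ has the form $(\zeta,\bar\zeta)^\top$. Since $\|T(n_j,0;E)^{-1}\|$ is bounded, we have $\inf_j|X_{n_j}|>0$. By Lemma~\ref{l.word}(b), for each large $j$ there is $n\le N_j^9$ with $|u(n)|\ge N_j^{\tau_j^6/3}$. Then $\Phi(|u(n)|)\ge n^2$ by \eqref{e.Phi}. The values $|u(n)|$ obtained in this way are unbounded, so infinitely many $n$ occur.

(b) We construct $p_j$-periodic potentials $V_j$ with spectra $\fe_j\subseteq[-3,3]$, starting from $V_2=0$ and $p_2=1$. Given $V_j$, choose $\tau_j$ and a large $N=N_j$ so that the good set $\mathcal E_j$ for $(V_j,\tau_j,N)$ satisfies $|\fe_j\setminus\mathcal E_j|\le2^{-j}$. For some $r\in\{1,\dots,2^{j+3}\}$, put $p_{j+1}=p_j(Q+r)$. Define $V_{j+1}$ by adding $v_n$ to $V_j$ at the sites $np_j+p_{j+1}\Z$, $1\le n\le Q$.

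We choose $r$ as follows. For $E\in\mathcal E_j$, the trace of the new transfer matrix over one period is
\[
\tr\big(R(rk)S_Q\big)=2|\alpha|\cos(rk+\arg\alpha),
\]
where $\alpha$ is the upper left entry of $S_Q$. By Lemma~\ref{l.word}(a), $E\notin\fe_{j+1}$ forces $|\sin(rk+\arg\alpha)|\le2N^{-1/4}$. If this happens for two values $r\ne r'$, then $|\sin((r-r')k)|\le4N^{-1/4}$. The measure of the set of such energies tends to $0$ as $N\to\infty$. Averaging over $r$, we find, for large $N$, a value with $|\mathcal E_j\setminus\fe_{j+1}|\le2^{-j}$.

The $V_j$ converge uniformly to a limit-periodic $V$, whose spectrum $\fe$ contains $\bigcap_j\fe_j$. Hence $|\fe|\ge4-\sum_{j\ge2}2^{1-j}=3$. Each element of the hull of $V$ is within $\|V-V_j\|_\infty$ of a translate of $V_j$. Once $V_j$ is fixed, we take all later $N_i$ so large that:
\begin{itemize}
\item[(i)] $|\fe\setminus\fe_j|\le2^{-j}$;
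\item[(ii)] $\gamma(E)\le1/j$ for $E\in\fe_j$, where $\gamma$ is the Lyapunov exponent of $V$;
\item[(iii)] for $|E|\le3$, transfer matrices over at most $2p_j$ sites change by at most $1$ when a translate of $V_j$ is perturbed by at most $\|V-V_j\|_\infty$.
\end{itemize}
For (ii), note that the transfer matrices of $V_j$ grow at most linearly, uniformly on $\fe_j$. So there is a length $n$ over which they all have norm less than $e^{n/j}$. This property is stable under small perturbations, and it implies (ii) by subadditivity.

By (i) and the Borel--Cantelli lemma, almost every $E\in\fe$ lies in $\mathcal E_j$ for all large $j$. By (ii), $\gamma(E)=0$ for these energies. Kotani theory gives $\Sigma_\ac=\fe$ up to a null set for almost every element of the hull. This extends to every element by \cite[Theorem~1.4]{LS99}, which states that $\Sigma_\ac$ can only increase on passing to a right limit.

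Finally, let $E\in\mathcal E_j$ and take any element of the hull. The range $[0,2p_{j+1}]$ contains a complete copy of the modified period of the nearby translate of $V_{j+1}$. By Lemma~\ref{l.word}(b) and (iii), there are $l,n$ in this range with $\|T(n,l;E)\|\ge N^{\tau_j^6}/C_j-1$, where $C_j$ does not depend on $N$. Since $\|T(n,l;E)\|\le\|T(n,0;E)\|\,\|T(l,0;E)\|$, we may take $N=N_j$ so large that $2p_{j+1}\le N^9$ and
\[
\max_{n\le N^9}\|T(n,0;E)\|\ge jN^{\tau_j^6/3}.
\]
For $j\ge1/\eta$, \eqref{e.Phi} now gives $\Phi(\eta\|T(n,0;E)\|)\ge n^2$ at the maximizing $n$. As in (a), infinitely many $n$ occur.
\end{proof}

\section{Proof of the Corollaries}\label{s.7}

\begin{proof}[Proof of Corollary~\ref{c.iff}]
The ``if'' statements follow from parts (b) and (c) of Theorem~\ref{t.upper}. For the converses, let $u$ be the solution with $u(0)=0$ and $u(1)=1$ in the example of Theorem~\ref{t.lower}(a), so that $|u(n)|\le\|T(n,0;E)\|$. If $\Phi$ is not polynomially bounded, then the mean in (a) is at least $L$ for infinitely many $L$.

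If $\liminf\log g(n)/\log n=0$, let $\Phi(t)$ be the number of $n\geq1$ with $g(n)\log(n+1)\le t$. This function is finite, non-decreasing, and not polynomially bounded. The inequality $\Phi(|u(n)|)\ge n^2$ implies $|u(n)|\ge g(n)\log(n+1)$. So the bound in (b) fails for almost every $E\in\Sigma_\ac$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.erg}]
Choose $\omega$ with a dense forward orbit for which $\Sigma_\ac=\{\gamma=0\}$ up to a null set. We have $T_\omega(l+n,l;E)=T_{\vartheta^l\omega}(n,0;E)$. Hence Theorem~\ref{t.upper}(c) and continuity give the first assertion.

By Fubini's theorem, for almost every $E$ with $\gamma(E)=0$, Theorem~\ref{t.upper}(b) holds for $\nu$-almost every $\omega$. By \eqref{e.conj},
\[
\|B_E(\omega)\|^{-1}\|T_\omega(n,0;E)\|\le\|B_E(\vartheta^n\omega)\|\le\|B_E(\omega)\|\,\|T_\omega(n,0;E)\|.
\]
The upper bound shows that the Birkhoff averages of $\|B_E\|^p$ are bounded for almost every $\omega$. Therefore $\|B_E\|\in L^p(\nu)$.

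For the last assertion, take the hull from Theorem~\ref{t.lower}(b) with its Haar measure. If $\int\Phi(\|B_E\|)\,d\nu<\infty$, then the Borel--Cantelli lemma gives $\Phi(\|B_E(\vartheta^n\omega)\|)<n^2$ for almost every $\omega$ and all large $n$. By the lower bound above, this contradicts Theorem~\ref{t.lower}(b) with $\eta=\|B_E(\omega)\|^{-1}$.
\end{proof}

\end{document}
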